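\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\mbQ}{\mathbb{Q}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mbR}{\mathbb{R}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcU}{\mathcal{U}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mfo}{\mathfrak{o}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Div}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}

\title{The base point free theorem in mixed characteristic}
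\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Kawamata--Shokurov base point free theorem in mixed characteristic, in every dimension and every residue characteristic, for klt pairs admitting a log resolution. The result is unconditional for regular schemes and for threefolds. As a consequence, a regular projective scheme over $\mbZ$ with nef and big canonical divisor has a finitely generated canonical ring.
\end{abstract}

\maketitle

\section{Introduction}

The base point free theorem of Kawamata and Shokurov is the step of the Minimal Model Program which turns numerical information into morphisms. Its proof relies on Kawamata--Viehweg vanishing, which fails in positive and mixed characteristic. The usual substitute is a theorem of Keel \cite{Kee99}, extended to mixed characteristic by Witaszek.

\begin{theorem}[{\cite[Theorem 1.2]{Wit22}}]\label{thm:keel}
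A nef line bundle $L$ on a scheme $X$ projective over an excellent base is semiample if and only if its restrictions to $X_{\mbQ}$ and to $\mathbb{E}(L)$ are semiample.
\end{theorem}

Here $\mathbb{E}(L)$ is the union of the integral subschemes on which $L$ is not big. This locus can be very singular, and it is all of $X$ when $L$ is not big. For these reasons, applications to the base point free theorem have been confined to low dimensions. Witaszek treated big line bundles on arithmetic threefolds with locally finite residue fields \cite[Corollary 1.3]{Wit22}. For $\mbQ$-factorial klt threefolds in mixed characteristic, the theorem is known if $L$ is big or if the residue characteristics are greater than five (\cite[Theorem H]{BMP23}, see also \cite{TY}). In dimension four, special cases of the Minimal Model Program are known assuming resolution of singularities \cite{HW,Wal26}. For partial results in higher dimensions over a field of positive characteristic, see \cite{CTX15}.

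In this article we prove the base point free theorem in all dimensions. Throughout the introduction, $\mfo$ is a Dedekind domain of characteristic zero whose residue fields are perfect, and $S$ is a scheme of finite type over $\mfo$. For instance, $\mfo$ may be $\mbZ$, $\mbZ_p$, a ring of integers, or the Witt vectors of a perfect field.

\begin{theorem}\label{thm:main}
Let $X$ be a normal integral scheme projective over $S$, and let $(X,\Delta)$ be a klt pair admitting a log resolution. Let $L$ be a nef Cartier divisor such that $L-(K_X+\Delta)$ is nef and big. Then $L$ is semiample.
\end{theorem}

All positivity notions are relative to $S$, the boundary is a $\mbQ$-divisor, and log resolutions are projective. Only one log resolution, that of $(X,\Delta)$ itself, is required. Thus nothing needs to be assumed when $X$ is regular and $\Delta$ has simple normal crossing support. The fibres of $X$ over $\mfo$ may be arbitrarily singular or non-reduced, and $X$ need not be flat over $\mfo$.

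\begin{corollary}\label{cor:regular}
Let $X$ be a regular integral scheme projective over $S$.
\begin{enumerate}
\item If $K_X$ is nef and big, then it is semiample. In particular, the canonical ring of $X$ is finitely generated.
\item If $-K_X$ is nef and big, then every nef line bundle on $X$ is semiample.
\end{enumerate}
\end{corollary}

We also obtain the contraction theorem, and we remove the restriction on the residue characteristics for threefolds over $S$.

\begin{corollary}\label{cor:contraction}
Let $(X,\Delta)$ be as in Theorem \ref{thm:main}. Let $\Phi$ be a $(K_X+\Delta)$-negative face of $\overline{\mathrm{NE}}(X/S)$ cut out by a nef Cartier divisor. Then there is a contraction of $X$ onto a projective $S$-scheme which contracts exactly the curves with class in $\Phi$.
\end{corollary}

\begin{corollary}\label{cor:threefolds}
If $\dim X\leq 3$, then Theorem \ref{thm:main} holds for every klt pair $(X,\Delta)$.
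\end{corollary}

\subsection{Further discussion}
We do not remove the hypothesis on the log resolution for singular pairs of dimension at least four. We prove that some multiple of $L$ is base point free, not that all large multiples are. The cone theorem and the existence of flips are not addressed.

Our main inputs are Bhatt's vanishing theorem \cite{Bha20,BMP23}, Keel's theorem, and the fibrewise criteria for semiampleness of Cascini--Tanaka \cite{CT20} and Witaszek \cite{Wit24}. The proof also adapts several known ideas.

The test ideals we use are those of Hacon--Lamarche--Schwede \cite{HLS}, and Lemma \ref{lem:sum} is proved by their Koszul method. Summation formulas go back to Musta\c{t}\u{a} \cite{Mus02}; see \cite{BMP24} for mixed characteristic. The join in Section \ref{s:gauges} is modelled on the geodesics between filtrations of Xu--Zhuang \cite{XZ21} and Blum--Liu--Xu--Zhuang \cite{BLXZ}, which are an algebraic counterpart of Berndtsson's convexity theorem \cite{Ber15}. Proposition \ref{prop:bottom} is close in spirit to Patakfalvi's semipositivity theorem \cite{Pat14}. The equivalence relation generated by $L$-trivial curves was studied in \cite{BCE02,Kee03,CT20}.

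\subsection{The idea of the proof of Theorem \ref{thm:main}}
By \cite{Wit24}, it suffices to show that $L$ is semiample on a fibre $X_0$ of positive characteristic. Call two points of $X_0$ equivalent if they are joined by a chain of $L$-trivial curves. We show that:
\begin{enumerate}
\item[(a)] this equivalence relation is closed;
\item[(b)] $L$ is big on every subvariety which is not generically covered by $L$-trivial curves;
\item[(c)] $L$ is torsion on every equivalence class.
\end{enumerate}
These properties imply semiampleness by Keel's theorem. Moreover, (c) follows from (a) and (b) applied to $\mathbb{P}(\mcO_X\oplus\mcO_X(L))$.

For (a) and (b), assume that $A=L-(K_X+\Delta)$ is ample. When $n\gg0$, the class $A+nL$ carries linear systems which are very singular at two given points, but only mildly singular outside an $L$-trivial closed set $T$. In characteristic zero, Nadel vanishing would separate the connected components of $T$ by sections of multiples of $L$. We obtain a numerical version of this statement by a convexity argument.

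We enlarge the class of valuations to a class of \emph{gauges}, whose discrepancy is defined through test ideals. Two gauges can be joined into a third, and the discrepancy drops by an amount governed by the positivity of $-(K_X+\Delta)$. Take a gauge which almost computes the worst singularity along one component of $T$, and join it with a small multiple of a gauge on another component. The result detects an even worse singularity, unless $L$ separates the two components numerically. This dichotomy gives both (a) and (b).

\section{Preliminaries}

Until Section \ref{s:proofs} we work in the following situation.

\begin{setting}\label{setting}
Let $(R,\mfm)$ be a complete Noetherian local domain whose residue field $k$ is uncountable, algebraically closed, and of characteristic $p>0$. Let $X$ be a normal integral projective $R$-scheme with $H^0(X,\mcO_X)=R$. Let $\pi\colon Y\to X$ be a projective birational morphism, with $Y$ regular and integral of dimension $d$. We are given:
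\begin{itemize}
\item a nef Cartier divisor $L$ and an ample $\mbQ$-divisor $A$ on $X$;
\item an effective divisor $E$ on $Y$ with $\pi_*\mcO_Y(E)=\mcO_X$;
\item an effective $\mbQ$-divisor $B$ on $Y$ such that
\[
K_Y+B-E\sim_{\mbQ}-\pi^*M,\qquad\text{where } M=A-L.
\]
\end{itemize}
We assume that $B=B'+B''$ with both summands effective, and that for some integer $\nu\geq1$ the following holds. The divisor $B'$ has simple normal crossing support and coefficients at most $1-1/\nu$, and $B''$ has multiplicity at most $\mu:=1/(3\nu)$ everywhere.
\end{setting}

We denote by $X_0$ and $Y_0$ the reduced closed fibres. Points are closed points, and curves are integral curves in the closed fibre. The local ring of $Y$ at any point has dimension $d$. We usually omit $\pi^*$, and we only take sections of those multiples of $A$ which are Cartier. A \emph{linear system} is an $R$-submodule of the sections of a line bundle. The orders $\ord_z$ and $\ord_\Gamma$ at a point $z$ and along a curve $\Gamma$ are always computed on $Y$. Recall that the order of a section is upper semicontinuous on an excellent regular scheme.

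A closed subset of $X_0$ or $Y_0$ is \emph{$L$-trivial} if $L$ has degree zero on all its curves. Two points of $X_0$ are \emph{equivalent} if they lie on a connected $L$-trivial closed subset.

We use two standard facts about constructibility. First, since $k$ is uncountable, a countable cover of a constructible set by constructible subsets has a finite subcover. Second, in a constructible family of closed subsets of $X_0$, being $L$-trivial is a constructible condition, and so is containing two given points in the same connected component. This follows from generic flatness and Stein factorisation.

A divisor $N$ on $Y$ is \emph{sufficiently ample} if $N-jH$ is nef for a fixed ample $H$ and $j\gg0$. By Fujita vanishing \cite{Klr03}, the twist of a given coherent sheaf by such an $N$ is globally generated and has no higher cohomology.

\subsection{Orders of vanishing}

\begin{lemma}\label{lem:curve}
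Let $\Gamma\subseteq Y_0$ be a curve and let $y\in\Gamma$. There is $e\geq0$ such that every non-zero section $\sigma$ of every line bundle $D$ on $Y$ satisfies
\[
\ord_y\sigma\cdot\mult_y\Gamma\leq e\ord_\Gamma\sigma+D\cdot\Gamma.
\]
\end{lemma}

\begin{proof}
Blow up $y$, and then further points, until the strict transform $\Gamma'$ is regular. The ideal of $y$ pulls back to $\mcO(-Z)$, where $Z\cdot\Gamma'=\mult_y\Gamma$. Embed the conormal bundle $\mathcal N$ of $\Gamma'$ in a sum of copies of a line bundle of degree $e\geq 0$. Put $j=\ord_\Gamma\sigma$. The leading term of $\sigma$ along $\Gamma'$ is a non-zero section of $\mathrm{Sym}^j\mathcal N\otimes\mcO(D-(\ord_y\sigma)Z)$. Hence $je+D\cdot\Gamma-\ord_y\sigma\cdot\mult_y\Gamma\geq0$.
\end{proof}

We deduce an inequality of Izumi type.

\begin{lemma}\label{lem:izumi}
Let $Z\subseteq Y_0$ be closed and connected, and let $z\in Z$. Let $P$ and $P'$ be $\mbQ$-divisors on $Y$, with $P'$ of degree zero on all curves in $Z$. There is $C>0$ such that
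\[
\ord_z\sigma\leq C(m+\ord_{z'}\sigma)
\]
for all $z'\in Z$, all $m\geq1$ and $n\geq0$, and all non-zero $\sigma\in H^0(Y,m(P+nP'))$.
\end{lemma}

\begin{proof}
For a fixed $z'$, join $z$ to $z'$ by a chain of curves in $Z$. Apply Lemma \ref{lem:curve} along the chain, using that $\ord_\Gamma\sigma\leq\ord_x\sigma$ for $x\in\Gamma$. This gives a constant depending on $z'$. For each integer $C$, the points $z'$ for which $C$ works form a closed set. These countably many sets increase with $C$ and cover $Z$, so one of them equals $Z$.
\end{proof}

\subsection{Test ideals}
For an integral scheme $Z$, let $Z^+$ be its normalisation in an algebraic closure of its function field. A $\mbQ$-Cartier $\mbQ$-divisor $D$ on $Z$ defines a line bundle $\mcO^+(D)$ on $Z^+$, which we also view as a quasi-coherent sheaf on $Z$. Write $H^i_{\mfm}(\mcF)$ for $H^iR\Gamma_{\mfm}R\Gamma(Z,\mcF)$. For quasi-coherent $\mcF$ on $Y$, duality identifies $\Ext^i(\mcF,\mcO_Y(N))$ with the Matlis dual of $H^{d-i}_{\mfm}(\mcF(K_Y-N))$.

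For an effective $\mbQ$-divisor $\Theta$ and a divisor $N$ on $Y$, put
\[
B^0(\Theta;N)=\{\phi(1)\mid\phi\in\Hom_Y(\mcO^+(\Theta),\mcO_Y(N))\}\subseteq H^0(Y,N).
\]
By duality, $B^0(\Theta;N)$ is the annihilator of the kernel of
\begin{equation}\label{eq:kernel}
H^d_{\mfm}(\mcO_Y(K_Y-N))\to H^d_{\mfm}(\mcO^+(K_Y-N+\Theta)).
\end{equation}
So it is the module of $+$-stable sections of \cite{BMP23}.

\begin{theorem}[{\cite{Bha20}, \cite[Corollaries 3.7 and 4.13]{BMP23}}]\label{thm:bhatt}
\leavevmode
\begin{enumerate}
\item Let $Z$ be an integral scheme proper over an excellent local ring of residue characteristic $p$ with maximal ideal $\mfm$. If $D$ is a big and semiample $\mbQ$-divisor on $Z$, then $H^i_{\mfm}(\mcO^+(-D))=0$ for $i<\dim Z$.
\item The module $B^0(\Theta;N)$ can be computed with alterations in place of finite covers. In particular, the kernel of \eqref{eq:kernel} is unchanged if $Y^+$ is replaced by $\widetilde Y^+$ for a projective birational morphism $\widetilde Y\to Y$.
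\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:sum}
Let $\sigma_1,\dots,\sigma_r$ be non-zero sections of a line bundle $P$ on $Y$, and let $t>t'>0$ be rational. Assume that $N-K_Y-\Theta-tP$ is big and semiample. Set
\[
\Sigma=\sum_\alpha B^0\Bigl(\Theta+\sum_j\alpha_j\Div\sigma_j;\,N\Bigr),
\]
where $\alpha\in\mbQ_{\geq0}^r$ and $\sum\alpha_j=t'$.
\begin{enumerate}
\item If $\sigma=\sum\sigma_j$ is non-zero, then $B^0(\Theta+t\Div\sigma;N)\subseteq\Sigma$.
\item If the $\sigma_j$ generate $P$, then $B^0(\Theta;N)\subseteq\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\widetilde Y$ be the normalised blow-up of the base ideal of the $\sigma_j$, and let $Z$ be their fixed divisor on $\widetilde Y$. Then the $\sigma_j$ generate $P'=P-Z$. For an effective $\mbQ$-Cartier $\mbQ$-divisor $\Theta'$ on $\widetilde Y$, let $\mcK(\Theta')$ be the kernel of \eqref{eq:kernel} formed with $\widetilde Y^+$ and $\Theta'$. It increases with $\Theta'$.

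Put $Q=N-K_Y-\Theta-tP$, so that $K_Y-N+\Theta+tZ\sim_{\mbQ}-Q-tP'$. Choose $q$ with $qt'\in\mbZ$ and $q(t-t')\geq r$. For $D=Q+uP'$ with $u\geq r/q$, the sections $\sigma_j^{1/q}$ give an exact Koszul complex on $\widetilde Y^+$:
\[
0\to\mcO^+(-D)\to\mcO^+(-D+\tfrac1qP')^{\oplus r}\to\dots\to\mcO^+(-D+\tfrac rqP')\to0.
\]
By Theorem \ref{thm:bhatt}(1), no term has $H^i_{\mfm}$ for $i<d$. Hence the first map is injective on $H^d_{\mfm}$. Using this $qt'$ times, starting from $u=t$, we get
\[
\mcK(\Theta+tZ)=\bigcap_\alpha\mcK\Bigl(\Theta+tZ+\sum\alpha_j(\Div\sigma_j-Z)\Bigr)\supseteq\bigcap_\alpha\mcK\Bigl(\Theta+\sum\alpha_j\Div\sigma_j\Bigr).
\]
Here $\alpha$ runs over the finitely many vectors in $\frac1q\mbZ_{\geq0}^r$ with sum $t'$. In (1) we have $Z\leq\Div\sigma$, and in (2) we have $Z=0$. Now take annihilators and use Theorem \ref{thm:bhatt}(2).
\end{proof}

The \emph{test ideal} $\tau(\Theta)\subseteq\mcO_Y$ is the sum, over all $N$, of the base ideals of the linear systems $B^0(\Theta;N)$ (cf.\ \cite{HLS}). It decreases as $\Theta$ increases. For an effective integral divisor $N'$ with canonical section $1_{N'}$, we have
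\[
B^0(\Theta+N';N+N')=B^0(\Theta;N)\cdot1_{N'}.
\]
It follows that $\tau(\Theta)\subseteq\mcO_Y(-\lfloor\Theta\rfloor)$, and that the stalk $\tau(\Theta)_z$ depends only on $\Theta$ near $z$. So this stalk is defined whenever $\Theta$ is effective near $z$.

\begin{lemma}\label{lem:tau}
Let $z\in Y$ be a point.
\begin{enumerate}
\item $H^0(Y,\tau(\Theta)\otimes\mcO_Y(N))=B^0(\Theta;N)$ for $N$ sufficiently ample.
\item If $0\neq f\in\mcO_{Y,z}$ and $g\in\tau(t\Div f)_z$, then $\ord_zg\geq t\ord_zf-d$.
\item If $\ord_z\Theta\leq\mu$, then $\tau(B+\Theta)_z=\mcO_{Y,z}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The ideal $\tau(\Theta)$ is generated by finitely many $\eta_i\in B^0(\Theta;N_i)$. For $N$ sufficiently ample, the left hand side is $\sum\eta_iH^0(Y,N-N_i)$, which lies in $B^0(\Theta;N)$. The other inclusion holds by definition.

(2) Let $x_1,\dots,x_d$ be regular parameters at $z$. Write $f$ as a sum of multiples of monomials of degree $\ord_zf$ in the $x_i$. After clearing denominators, apply Lemma \ref{lem:sum}(1) with $N$ sufficiently ample. This shows that $\tau(t\Div f)_z$ lies in a sum of ideals $\tau(\sum\gamma_i\Div x_i)_z$ with $\sum\gamma_i=t'\ord_zf$. Each of these lies in $(\prod x_i^{\lfloor\gamma_i\rfloor})$. Now let $t'\to t$.

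(3) Put $O=\mcO_{Y,z}$. Choose regular parameters such that $B'\leq(1-1/\nu)\Div(x_1\cdots x_d)$ near $z$, and set $y_i=x_i^{1/\nu}$. Choose $u\in O^+$ whose divisor is $B''+\Theta$ near $z$. Any extension of $\ord_z$ to $O^+$ takes the value $1/\nu$ on each $y_i$, and a value at most $2\mu<1/\nu$ on $u$. Thus $u\notin(y_1,\dots,y_d)O^+$.

By Theorem \ref{thm:bhatt}(1), the local cohomology of $O^+$ vanishes in degrees below $d$. So the natural map from $O^+/(y_1,\dots,y_d)$ to $H^d_{\mfm_z}(O^+)$ is injective. It factors through multiplication by $(y_1\cdots y_d)^{\nu-1}$ into $O^+/\mfm_zO^+$. Hence $(y_1\cdots y_d)^{\nu-1}u\notin\mfm_zO^+$. For $\mcF=\mcO^+(B+\Theta)$, this implies that $1\notin\mfm_z\mcF_z$. So there is a map $\mcF\to k(z)$ which is non-zero on $1$.

Let $H$ be ample. It remains to lift this map to $\mcF\to\mcO_Y(jH)$ for $j\gg0$, and the obstruction lies in $\Ext^1(\mcF,\mfm_z(jH))$. In fact, $\Ext^i(\mcF,\mathcal G(jH))=0$ for every coherent $\mathcal G$, every $i>0$, and $j\gg0$. For line bundles $\mathcal G$, this follows from duality and Theorem \ref{thm:bhatt}(1). The general case follows by descending induction on $i$: every $\mathcal G$ is a quotient of a sum of line bundles, and these groups vanish for $i>d$ because $Y$ is regular.
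\end{proof}

\section{Gauges and their joins}\label{s:gauges}

\subsection{Gauges}

\begin{definition}\label{def:gauge}
Let $z\in Y$ be a point, let $e$ be a local equation of $E$ at $z$, and let $a\in\mbR$. A \emph{gauge of discrepancy $a$ centred at $z$} is a function $G\colon\mcO_{Y,z}\to[0,\infty]$ such that
\[
G(0)=\infty,\quad G(1)=0,\quad G(f+g)\geq\min\{G(f),G(g)\},\quad G(fg)\geq G(f)+G(g),
\]
and such that, for all $f\neq0$ and all rational $t>0$,
\begin{equation}\label{eq:gauge}
ge\in\tau(B+t\Div f)_z\quad\Longrightarrow\quad G(g)\geq tG(f)-a.
\end{equation}
\end{definition}

The discrepancy is part of the data and need not be optimal. Multiplying $G$ and $a$ by a positive number gives another gauge. Since $G$ is unchanged under multiplication by units, it can be evaluated on sections of line bundles on $Y$ and on $X$. For a linear system $V$, we let $G(V)$ be the minimum of $G$ on $V$.

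Applying \eqref{eq:gauge} to a product of powers of functions $f_j$, we see that
\begin{equation}\label{eq:gauge2}
ge\in\tau\Bigl(B+\sum\alpha_j\Div f_j\Bigr)_z\quad\Longrightarrow\quad G(g)\geq\sum\alpha_jG(f_j)-a.
\end{equation}

\begin{lemma}\label{lem:gauge}
\leavevmode
\begin{enumerate}
\item Every gauge satisfies $a\geq0$ and $G(f)\leq(a/\mu)\ord_zf$ for $f\neq0$.
\item For every $z$, the function $\ord_z$ is a gauge of discrepancy $a_*:=d+\max_{y}\ord_yE$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:tau}(3), we may take $g=1$ in \eqref{eq:gauge} whenever $t\ord_zf\leq\mu$. This gives (1). Part (2) follows from Lemma \ref{lem:tau}(2).
\end{proof}

\subsection{The join}\label{ss:join}
The morphism $\pi$ is the blow-up of an ideal. So we may fix an effective divisor $F$ on $Y$ and $\delta_0>0$ such that $A-\delta F$ is ample for $0<\delta\leq\delta_0$. To $D=(x,y,j)\in\mbR^3$ we associate the divisor $xA+yL-jF$ on $Y$, and we write $D_X=xA+yL$ and $j(D)=j$. In particular, $A$, $L$, and $M$ are regarded as vectors in $\mbR^3$.

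Let $\Lambda\subseteq\mbZ^3$ be the lattice of vectors for which $xA$ is Cartier. Let $\mcC$ be the open cone given by $x>0$, $y>0$, and $0<j<\delta_0x$. It consists of ample divisors. For $D\in\Lambda\cap\mcC$, multiplication by $1_F^{j(D)}$ embeds $H^0(Y,D)$ in $H^0(X,D_X)$.

Fix gauges $G_0$ and $G_1$ of discrepancies $a_0$ and $a_1$. Their centres may differ. For a non-zero section $s\in H^0(X,D_X)$ with $D\in\Lambda$, let $J(s)$ be the supremum of the numbers $\lambda\geq0$ for which some power of $s$ can be written as
\[
s^n=\sum_j\sigma_j,\qquad G_0(\sigma_j)+G_1(\sigma_j)\geq n\lambda,
\]
with $\sigma_j\in H^0(X,nD_X)$. Put $J(0)=\infty$. We call $J$ the \emph{join} of $G_0$ and $G_1$. It satisfies $J\geq G_0+G_1$ and
\[
J(ss')\geq J(s)+J(s'),\qquad J(s^n)=nJ(s),\qquad J(s+s')\geq\min\{J(s),J(s')\},
\]
where the last inequality follows from the binomial theorem. We evaluate $J$ on $H^0(Y,D)$ through the embedding above.

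\begin{lemma}\label{lem:free}
Let $D$ be one of the above Cartier divisors on $X$ or $Y$. Suppose that $D$ is ample and is generated by sections with $J\geq\lambda\geq 0$. Then $J\geq m\lambda$ on $H^0(mD)$ for all $m\geq1$.
\end{lemma}

\begin{proof}
Let $V$ be the span of these sections. For $i_0\gg0$, we have $H^0(iD)=V^{i-i_0}H^0(i_0D)$ for all $i\geq i_0$. Apply this to high powers of a section of $mD$.
\end{proof}

For rational $D\in\mcC$, define
\[
c(D)=\inf\{J(s)/m\mid m\geq1,\ mD\in\Lambda,\ s\in H^0(Y,mD)\}.
\]
The function $c$ is non-negative and homogeneous, and it is superadditive by Lemma \ref{lem:free}. Hence, if $c$ is finite at one point, then it is finite everywhere and extends to a continuous concave function on $\mcC$.

The next lemma says that the join inherits \eqref{eq:gauge}.

\begin{lemma}\label{lem:trace}
Let $P,N\in\Lambda$ have $j(P)=j(N)=0$. Let $0\neq s\in H^0(X,P)$ and let $t>0$ be rational. Assume that $N+M-tP$ is ample on $X$. Then every element $\eta$ of
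\[
B^0(B+t\Div\pi^*s;\,N+E)\subseteq H^0(Y,N+E)=H^0(X,N)
\]
satisfies $J(\eta)\geq tJ(s)-a_0-a_1$.
\end{lemma}

\begin{proof}
Write $s^n=\sum\sigma_j$ with $G_0(\sigma_j)+G_1(\sigma_j)\geq n\lambda$, and take $t'<t$. The divisor $N+E-K_Y-B-tP$ is $\mbQ$-linearly equivalent to $\pi^*(N+M-tP)$, so it is big and semiample. By Lemma \ref{lem:sum}(1), $\eta$ is a sum of sections
\[
\eta_\alpha\in B^0\Bigl(B+\sum\alpha_j\Div\pi^*\sigma_j;\,N+E\Bigr),\qquad\sum\alpha_j=t'/n.
\]
Each $\eta_\alpha$ is a section of $N$ on $X$. By \eqref{eq:gauge2}, we have $G_i(\eta_\alpha)\geq\sum\alpha_jG_i(\sigma_j)-a_i$ for $i=0,1$. Adding these inequalities gives $J(\eta_\alpha)\geq t'\lambda-a_0-a_1$. Now let $t'\to t$ and $\lambda\to J(s)$.
\end{proof}

We now turn the join back into a gauge. This is where the positivity of $M$ will be exploited.

\begin{proposition}\label{prop:bottom}
Assume that $c$ is finite and is differentiable at $H\in\mcC$, with differential $\ell\colon\mbR^3\to\mbR$. Then there is a gauge $G$ of discrepancy $a_0+a_1-\ell(M)$ such that
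\[
G(s)\geq J(s)-\ell(P)
\]
for all $P\in\Lambda$ with $j(P)=0$ and all $s\in H^0(X,P)$.
\end{proposition}

\begin{proof}
By concavity and homogeneity, $\ell\geq c$ on $\mcC$ and $\ell(H)=c(H)$. Choose a sequence $D_i\in\Lambda$ which tends to infinity within bounded distance of the ray $\mbR_{>0}H$. For every fixed $P\in\mbQ^3$, the divisor $D_i+P$ lies in $\mcC$ and is sufficiently ample for $i\gg0$. Differentiability at $H$ gives
\begin{equation}\label{eq:tube}
\ell(D_i+P)-c(D_i+P)\longrightarrow0.
\end{equation}

\medskip\noindent\textbf{Step 1.} We construct $G$.

For $D\in\Lambda\cap\mcC$ and $\lambda\in\mbR$, let $\mfa(D,\lambda)\subseteq\mcO_Y$ be the base ideal of
\[
\{s\in H^0(Y,D)\mid J(s)\geq\ell(D)+\lambda\}.
\]
We have $\mfa(D,\lambda)\mfa(D',\lambda')\subseteq\mfa(D+D',\lambda+\lambda')$. By \eqref{eq:tube}, for every $\epsilon>0$ and $i\gg0$,
\begin{equation}\label{eq:ideals}
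\mfa(D_i,-\epsilon)=\mcO_Y\qquad\text{and}\qquad\mfa(D,\lambda)\subseteq\mfa(D_i,\lambda-\epsilon).
\end{equation}

There is a point $z$ at which all the ideals $\mfa(D,\lambda)$ with $\lambda>0$ are non-trivial. Otherwise, quasi-compactness and \eqref{eq:ideals} would give $\mfa(D_i,\lambda)=\mcO_Y$ for some $i$ and some $\lambda>0$. Lemma \ref{lem:free} would then give $c(D_i)>\ell(D_i)$, which is impossible.

For $f\in\mcO_{Y,z}$, set
\[
G(f)=\sup\{\lambda\mid f\in\mfa(D,\lambda)_z\text{ for some }D\}.
\]
By \eqref{eq:ideals} and the choice of $z$, this function satisfies all the conditions of Definition \ref{def:gauge} except possibly \eqref{eq:gauge}.

Let $s\in H^0(X,P)$. Multiplying $s$ by a section of $D_i-P$ which does not vanish at $z$, we get $G(s)\geq J(s)+c(D_i-P)-\ell(D_i)$. By \eqref{eq:tube}, the right hand side tends to $J(s)-\ell(P)$.

\medskip\noindent\textbf{Step 2.} We verify \eqref{eq:gauge}.

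Let $f\neq0$ and $\lambda<G(f)$. Locally at $z$ we can write $f=\sum h_js_j$, where $h_j\in\mcO_{Y,z}$ and the $s_j$ are sections of some $D$ with $J(s_j)>\ell(D)+\lambda$. For $i\gg0$, choose a section $u$ of $D_i-D$ which does not vanish at $z$ and for which all the $uh_j$ are global sections. Put $s=\sum(uh_j)s_j$ and $D'=D_i$. By \eqref{eq:tube}, for $i$ large we have
\[
s\in H^0(Y,D'),\qquad J(s)\geq\ell(D')+\lambda,\qquad\Div s=\Div f\text{ near }z.
\]
We now fix $D'$ and $s$.

Put $\Theta=B+t\Div s$ and $\mathfrak g=(\tau(\Theta):\mcO_Y(-E))$. We must bound $G$ from below on $\mathfrak g_z$. Take $i\gg0$, so that $\mathfrak g\otimes\mcO_Y(D_i)$ is globally generated, and let $\eta$ be one of its sections. By Lemma \ref{lem:tau}(1), we have $\eta1_E\in B^0(\Theta;D_i+E)$. Moreover,
\[
D_i+E-K_Y-\Theta\sim_{\mbQ}P_i:=D_i+M-tD'\in\mcC.
\]

Choose $q$ such that $qP_i\in\Lambda$ is generated by sections $g_1,\dots,g_r$. Fix rational numbers $0<\theta<\theta'<1$. Apply Lemma \ref{lem:sum}(2) to the $g_j$, with exponents $\theta'/q$ and $\theta/q$. It expresses $\eta1_E$ as a sum of elements of modules
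\[
B^0\Bigl(\Theta+\sum\alpha_j\Div g_j;\,D_i+E\Bigr)=B^0\bigl(B+\tfrac1n\Div s';\,D_i+E\bigr).
\]
Here $n$ is sufficiently divisible, and $s'=s^{nt}\prod g_j^{n\alpha_j}$ is a section of $n(tD'+\theta P_i)$. It satisfies
\[
\tfrac1nJ(s')\geq t\ell(D')+t\lambda+\theta c(P_i).
\]

Now regard $s'$ as a section on $X$. Since $j(tD'+\theta P_i)\leq j(D_i)$, multiplication by $1_F^{j(D_i)}$ maps the module above into
\[
B^0\bigl(B+\tfrac1n\Div\pi^*s';\,(D_i)_X+E\bigr).
\]
The divisor $(D_i)_X+M-(tD'+\theta P_i)_X=(1-\theta)(P_i)_X$ is ample, so Lemma \ref{lem:trace} applies. Letting $\theta\to1$, we obtain
\[
J(\eta)\geq t\ell(D')+t\lambda+c(P_i)-a_0-a_1.
\]
By \eqref{eq:tube}, the right hand side equals $\ell(D_i)+t\lambda+\ell(M)-a_0-a_1-o(1)$, where the error is independent of $\eta$. The sections $\eta$ generate $\mathfrak g$. Hence $G\geq t\lambda-(a_0+a_1-\ell(M))$ on $\mathfrak g_z$. Finally, let $\lambda\to G(f)$.
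\end{proof}

\section{Separation of $L$-trivial subsets}

\subsection{A numerical connectedness principle}\label{ss:separation}
Let $V\subseteq H^0(X,m_0(A+n_0L))$ be a non-zero linear system, where $n_0\geq0$ is rational and $m_0(A+n_0L)\in\Lambda$. For a point $z\in Y$ and a gauge $G$, put
\[
o_V(z)=\frac{\ord_zV}{m_0},\qquad w(G)=\frac{G(V)}{2m_0}.
\]
Let $T\subseteq X_0$ be a closed set which contains $\pi(z)$ whenever $o_V(z)\geq2\mu$. For a connected component $T'$ of $T$, let $\rho(T')$ be the supremum of $w(G)$ over all gauges of discrepancy $1$ centred over $T'$. By Lemma \ref{lem:gauge},
\begin{equation}\label{eq:rho}
\frac{1}{2a_*}\max_{\pi^{-1}(T')}o_V\ \leq\ \rho(T')\ \leq\ \frac{1}{2\mu}\max_{\pi^{-1}(T')}o_V.
\end{equation}
Every gauge of discrepancy $a$ centred over $T'$ satisfies $w(G)\leq\rho(T')a$. For $a>0$ this follows by rescaling, and for $a=0$ from Lemma \ref{lem:gauge}(1).

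\begin{lemma}\label{lem:W}
There is a linear system $W'\subseteq H^0(X,b'A)$, for some $b'\geq 1$, with no base points in $X_0\setminus T'$ and with the following property. Every gauge $G$ of discrepancy $1$ centred over $T'$ satisfies $G(W')\geq w(G)-1$.
\end{lemma}

\begin{proof}
Let $\mathfrak i=\sum_{0\neq s\in V}\tau(B+\frac1{2m_0}\Div\pi^*s)$. By \eqref{eq:gauge}, we have $G\geq w(G)-1$ on the stalk of $\mathfrak i$ at the centre of $G$. By Lemma \ref{lem:tau}(3), all points of the closed subscheme $Z\subseteq X$ defined by $\pi_*\mathfrak i$ lie in $T$.

Since $R$ is henselian, the connected components of $Z$ correspond to those of $Z\cap X_0$. Let $I'$ be the ideal of the union of the components which meet $T'$. Take $W'=H^0(X,I'\otimes\mcO_X(b'A))$ for $b'$ large and divisible.
\end{proof}

The following proposition is the heart of the article.

\begin{proposition}\label{prop:separation}
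Let $T_1$ be a connected component of $T$ with $\rho:=\rho(T_1)>1$. Let $G_0$ be a gauge of discrepancy $1$ centred at a point $z_0$. Let $W\subseteq H^0(X,bA)$ be a linear system without base points on $T_1$. Suppose that for some $\beta>0$,
\[
G_0(W)\geq\beta b\qquad\text{and}\qquad w(G_0)\geq\rho-\beta/8.
\]
Put $\gamma=\beta\mu/(3(n_0+2))$. Then for every integer $n\geq1$, there exist $m\geq1$, a point $z_1$ over $T_1$, and a non-zero $\sigma\in H^0(X,m(A+nL))$ such that
\[
\ord_{z_1}\sigma\leq m\qquad\text{and}\qquad\ord_{z_0}\sigma\geq(\gamma n-1)m.
\]
\end{proposition}

\begin{proof}
Fix $n$. Let $W_1\subseteq H^0(X,b_1A)$ be given by Lemma \ref{lem:W} for $T_1$, and put $\kappa=(\rho-1)/2$. Let $C$ be given by Lemma \ref{lem:izumi} for $Z=Y_0$, $z=z_0$, $P=A+nL$, and $P'=0$. Choose $0<\epsilon\leq1$ such that
\[
\epsilon\beta b_1\leq\kappa\qquad\text{and}\qquad3b_1\epsilon(2C+1)<\kappa\mu.
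\]
Next, choose a gauge $G_1$ of discrepancy $1$, centred at a point $z_1$ over $T_1$, such that
\[
w(G_1)\geq\rho-\min\{\kappa,\epsilon\beta/8\}.
\]
Then $G_1(W_1)\geq\kappa$. Let $J$ be the join of $\epsilon G_0$ and $G_1$, and let $c$ be the associated function on $\mcC$. Finally, choose a rational $0<\delta<\delta_0/2$ with $\delta\ord_{z_1}F\leq\epsilon$, and put $H_0=(1,n,\delta)\in\mcC$.

\medskip\noindent\textbf{Step 1.} We bound $c(H_0)$ from above.

Let $0\leq c'<c(H_0)$. Take a section of a multiple of $H_0$ which does not vanish at $z_1$. Some power of it, regarded as a section of $m(A+nL)$ on $X$, is a sum of sections on which $\epsilon G_0+G_1\geq mc'$. This power has order $m\delta\ord_{z_1}F$ at $z_1$. So one of the summands $\sigma$ has at most this order. Using Lemma \ref{lem:gauge}(1), we get
\begin{equation}\label{eq:sigma}
\ord_{z_1}\sigma\leq\epsilon m\qquad\text{and}\qquad\mu mc'\leq\epsilon\ord_{z_0}\sigma+\epsilon m.
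\end{equation}
By the choice of $C$, we have $\ord_{z_0}\sigma\leq2Cm$. Hence $c(H_0)\leq\epsilon(2C+1)/\mu$. In particular, $c$ is finite.

\medskip\noindent\textbf{Step 2.} We estimate the differential of $c$.

The systems $W$ and $W_1$ have no common base point. Moreover, $J\geq\epsilon\beta b$ on $W$ and $J\geq\epsilon\beta b_1$ on $W_1$. Thus $bb_1A$ is generated by sections with $J\geq\epsilon\beta bb_1$.

Let $(1,y,j)\in\mcC$ be rational, and let $0<\theta<1$ be rational. Write $A+yL$ as the sum of $\theta A$ and an ample divisor. Lemma \ref{lem:free}, applied on $X$, gives $c(1,y,j)\geq\theta\epsilon\beta$. Therefore $c(1,y,j)\geq\epsilon\beta$.

A concave function is differentiable almost everywhere. Let $H=(x_H,y_H,j_H)$ be a point of differentiability close to $H_0$, and let $\ell$ be the differential at $H$. Since $\ell\geq c\geq0$ on $\mcC$, we have
\begin{equation}\label{eq:ell}
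\ell(A)\geq\epsilon\beta,\qquad\ell(L)\geq0,\qquad\ell(A)\leq2c(H),\qquad y_H\ell(L)\leq c(H).
\end{equation}
For the last two inequalities, we use that $H-\frac12A$ and $H-y_HL$ lie in $\overline{\mcC}$. By Step 1 and the choice of $\epsilon$, we have $b_1\ell(A)<\kappa$ when $H$ is close enough to $H_0$.

\medskip\noindent\textbf{Step 3.} We bound $c(H_0)$ from below.

Proposition \ref{prop:bottom} gives a gauge $G$ of discrepancy $1+\epsilon-\ell(A)+\ell(L)$. It satisfies $G(W_1)\geq\kappa-b_1\ell(A)>0$. So its centre lies over a base point of $W_1$, and hence over $T_1$. It also satisfies
\[
w(G)\geq w(G_1)+\epsilon w(G_0)-\frac{\ell(A)+n_0\ell(L)}2\geq\rho(1+\epsilon)-\frac{\epsilon\beta}4-\frac{\ell(A)+n_0\ell(L)}2.
\]
On the other hand, $w(G)\leq\rho\,(1+\epsilon-\ell(A)+\ell(L))$. Since $\rho>1$, these two inequalities give
\[
\ell(A)-\ell(L)\leq\frac{\epsilon\beta}4+\frac{\ell(A)+n_0\ell(L)}2.
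\]
Together with $\ell(A)\geq\epsilon\beta$, this yields $\ell(L)\geq\epsilon\beta/(2(n_0+2))$. Using \eqref{eq:ell} and letting $H\to H_0$, we conclude that
\[
c(H_0)\geq\frac{n\epsilon\beta}{2(n_0+2)}.
\]
We may therefore take $c'=n\epsilon\beta/(3(n_0+2))$ in \eqref{eq:sigma}. This gives the required section.
\end{proof}

\subsection{Linear systems which are singular only along $L$-trivial sets}
For $y\in Y_0$ and integers $t\geq1$, $m\geq1$, and $n\geq0$, put
\begin{align*}
V_y(t;m,n)&=\{s\in H^0(X,m(A+nL))\mid\ord_ys>tm\},\\
Z_y(t;m,n)&=\{z\in Y_0\mid\ord_zs\geq2\mu m\text{ for all }s\in V_y(t;m,n)\}.
\end{align*}
The second set is closed and contains $y$.

\begin{lemma}\label{lem:thick}
For every $y$ and $t$, there are $m$ and $n$ such that $Z_y(t;m,n)$ is $L$-trivial.
\end{lemma}

\begin{proof}
We drop $y$ and $t$ from the notation. First we show that if $n'\geq n$, then $Z(m',n')\subseteq Z(m,n)$ for all sufficiently divisible $m'$. Fix an integer $i>tm$ and let $m'=jm(i+1)$ with $j\gg0$. The divisor $m'(A+n'L)-jim(A+nL)$ is $j$ times a fixed ample divisor, so it is base point free. If $s\in V(m,n)$ and $u$ is a section of this divisor, then $s^{ji}u\in V(m',n')$, because $ji(tm+1)>tm'$. The inclusion follows.

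By Noetherianity, one of the sets $Z(m,n)$ is therefore contained in all the others. So it suffices to show that a curve $\Gamma$ with $L\cdot\Gamma>0$ is not contained in every $Z(m,n)$.

Choose a rational $0<\delta\leq\delta_0$ with $\delta\ord_\Gamma F<\mu$. Choose a very ample divisor $H'$ on $Y$ with sections $x_1,\dots,x_{d-1}$ which generate the ideal of $\Gamma$ at its generic point. Let $u$ be a section of $H'$ which does not vanish along $\Gamma$. Choose a rational $0<\theta<\mu$ such that $P=A-\delta F-\theta H'$ is ample.

For fixed $n$ and for $m$ large and divisible, the restriction of $H^0(Y,m(P+nL))$ to $\Gamma$ has dimension at least $mn$. Consider the sections
\[
x^\alpha\,u^{\theta m-|\alpha|}\,h\,1_F^{\delta m}\in H^0(X,m(A+nL)),\qquad|\alpha|<\theta m,\quad h\in H^0(Y,m(P+nL)).
\]
Their leading terms along $\Gamma$ show that the quotient of $H^0(X,m(A+nL))$ by the sections with $\ord_\Gamma\geq2\mu m$ has length at least $mn\binom{\theta m+d-2}{d-1}$. On the other hand, $V(m,n)$ has colength at most $\binom{tm+d}{d}$.

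Both bounds have degree $d$ in $m$. For $n$ large, the first has the larger leading coefficient. Hence, for such $n$ and large $m$, some $s\in V(m,n)$ has $\ord_\Gamma s<2\mu m$.
\end{proof}

We need these systems to be uniform in $y$.

\begin{lemma}\label{lem:uniform}
Assume that $X_0$ is not $L$-trivial, and fix $t$. We can choose $(m_y,n_y)$ from a finite list, constructibly in $y\in Y_0$, so that the following holds for $V_y=V_y(t;m_y,n_y)$ and $T_y=\pi(Z_y(t;m_y,n_y))$.
\begin{enumerate}
\item The sets $T_y$ are $L$-trivial and form a constructible family.
\item The numbers $o_{V_y}(z)$ are bounded independently of $y$ and $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
We claim that for fixed $m$, $n$, and $j$, the set
\[
\{(y,z)\in Y_0\times Y_0\mid\ord_zs<j\text{ for some }s\in V_y(t;m,n)\}
\]
is constructible. Let $\mathcal H=H^0(X,m(A+nL))$, let $N>\max\{tm,j\}$, and let $q=p^N$. Choose $e_1,\dots,e_r\in\mathcal H$ lifting bases of the spaces $\mfm^i\mathcal H/\mfm^{i+1}\mathcal H$ for $i<N$. Since $k$ is perfect, every element of $\mathcal H$ is congruent modulo $\mfm^N\mathcal H$ to $s_a=\sum a_i^qe_i$ for some $a\in R^r$.

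Consider the section $s=\sum\xi_i^qe_i$ on the regular scheme $Y\times\mathbb A^r$, where the $\xi_i$ are the coordinates. Let $\mathfrak n$ be the maximal ideal of the point $(z,\bar a)$. Since $p\in\mathfrak n$, we have $\xi_i^q\equiv a_i^q$ modulo $\mathfrak n^N$. So $\min\{N,\ord_zs_a\}=\min\{N,\ord_{(z,\bar a)}s\}$, and this is upper semicontinuous in $(z,\bar a)\in Y_0\times\mathbb A^r_k$. The claim now follows from Chevalley's theorem.

By the claim, the points $y$ for which $Z_y(t;m,n)$ is $L$-trivial form a constructible set. By Lemma \ref{lem:thick}, these countably many sets cover $Y_0$, so finitely many of them do. This gives (1).

Since $X_0$ is not $L$-trivial, each $V_y$ is non-zero. The constructible sets $\{(y,z)\mid\ord_zV_y<j\}$ therefore cover $Y_0\times Y_0$, and (2) follows in the same way.
\end{proof}

\subsection{The equivalence relation}

\begin{theorem}\label{thm:numerical}
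In Setting \ref{setting}, the following hold.
\begin{enumerate}
\item The equivalence relation is closed in $X_0\times X_0$, and its classes are $L$-trivial.
\item For every $y\in Y_0$ there is $\gamma>0$ such that $L\cdot\Gamma\geq\gamma\mult_y\Gamma$ for all curves $\Gamma\ni y$ with $L\cdot\Gamma>0$.
\item Let $Z\subseteq X_0$ be an integral closed subscheme on which $L$ is not big. Then every point of some dense open subset of $Z$ lies on an $L$-trivial curve in $Z$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $X_0$ is not $L$-trivial. Take $V_y$ and $T_y$ from Lemma \ref{lem:uniform} with $t=4a_*+1$.

We shall use products of linear systems. If $V'\subseteq H^0(X,m'(A+n'L))$ and $V''\subseteq H^0(X,m''(A+n''L))$, let $V'*V''$ be the span of $(V')^{m''}(V'')^{m'}$. This is a system as in Subsection \ref{ss:separation}, with $n_0=(n'+n'')/2$ and $o_{V'*V''}=(o_{V'}+o_{V''})/2$.

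\medskip\noindent\textbf{Step 1.} We show that if $\pi(y)$ and $\pi(z)$ are equivalent, then they lie in the same connected component of $T_y\cup T_z$.

Suppose that they lie in distinct components $T_0$ and $T_1$. Apply Subsection \ref{ss:separation} with $V=V_y*V_z$ and $T=T_y\cup T_z$. By \eqref{eq:rho}, both $\rho(T_0)$ and $\rho(T_1)$ exceed $1$. By symmetry, we may assume that $\rho(T_0)\geq\rho(T_1)$.

Let $W\subseteq H^0(X,bA)$ be given by Lemma \ref{lem:W} for $T_0$, and put $\beta=(\rho(T_0)-1)/(2b)$. Choose a gauge $G_0$ of discrepancy $1$, centred at a point $z_0$ over $T_0$, with $w(G_0)\geq\rho(T_0)-\beta/8$. Then $G_0(W)\geq\beta b$. So Proposition \ref{prop:separation} gives, for every $n$, a section $\sigma$ of $m(A+nL)$ with $\ord_{z_0}\sigma\geq(\gamma n-1)m$ and $\ord_{z_1}\sigma\leq m$, for some $z_1$ over $T_1$.

However, $T_0$ and $T_1$ lie in a single connected $L$-trivial closed set, and its preimage in $Y_0$ is again connected and $L$-trivial. Lemma \ref{lem:izumi} gives $\ord_{z_0}\sigma\leq2Cm$, with $C$ independent of $n$. This is a contradiction for $n\gg0$.

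\medskip\noindent\textbf{Step 2.} We prove (1).

The converse of Step 1 is clear. So the equivalence relation is constructible, by Lemma \ref{lem:uniform}.

For each Hilbert polynomial, take the closure in the Hilbert scheme of $X_0$ of the locus of reduced, connected, one-dimensional $L$-trivial subschemes. All members of the resulting proper family are connected, and they are $L$-trivial because $L$ is nef. The pairs of points lying on a common member form a closed subset of the relation. These countably many closed sets and the diagonal cover the relation. Hence finitely many of them do, and the relation is closed.

Let $\Gamma$ be a curve in the class of $x$. By the above, there is a family of connected $L$-trivial curves over a smooth projective curve which has two sections, one mapping to $x$ and the other onto $\Gamma$. After a finite base change, we can link these sections by a chain of smooth fibred surfaces mapping to $X_0$, in which consecutive surfaces have sections with the same map to $X_0$. On each surface, $L$ is nef and has degree zero on the fibres. By the Hodge index theorem, it is numerically proportional to a fibre, so it has the same degree on all sections. Therefore $L\cdot\Gamma=0$.

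\medskip\noindent\textbf{Step 3.} We prove (2).

Let $j_0$ be a bound for all the numbers $o_{V_z}(z')$. Choose an integer $t'$ with $t'/(4a_*)\geq(2\mu+j_0)/(4\mu)$. By Lemma \ref{lem:thick}, there is a system $V'=V_y(t';m',n')$ for which $T'=\pi(Z_y(t';m',n'))$ is $L$-trivial. Put $G_0=\ord_y/a_*$. Choose $b$ such that the system $W$ of sections of $bA$ vanishing at $\pi(y)$ has no other base point, and put $\beta=1/(a_*b)$.

Let $\Gamma\ni y$ be a curve with $L\cdot\Gamma>0$. The set $T'$ meets only finitely many classes. By (1), we can choose $z\in\Gamma$ such that $\pi(z)$ lies in none of them. Take $V=V'*V_z$ and $T=T'\cup T_z$, and let $T_1$ be the component of $T$ containing $\pi(z)$. Then $T_1$ is disjoint from $T'$. Hence \eqref{eq:rho} gives
\[
1<\rho(T_1)\leq\frac{2\mu+j_0}{4\mu}\leq w(G_0).
\]
So Proposition \ref{prop:separation} applies. Since $n_z$ is bounded and $\beta$ is fixed, its conclusion holds with a constant $\gamma>0$ which is independent of $\Gamma$ and $z$.

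By Lemma \ref{lem:izumi} for $\pi^{-1}(T_1)$, the resulting sections $\sigma$ satisfy $\ord_\Gamma\sigma\leq\ord_z\sigma\leq2Cm$, with $C$ independent of $n$. Lemma \ref{lem:curve} now gives
\[
(\gamma n-1)\mult_y\Gamma\leq2Ce+(A+nL)\cdot\Gamma.
\]
Dividing by $n$ and letting $n\to\infty$ proves (2).

\medskip\noindent\textbf{Step 4.} We prove (3).

Choose an integral closed subscheme $\widetilde Z\subseteq Y_0$ which dominates $Z$ and is finite over a dense open subset $U\subseteq Z$. Suppose that $x\in U$ lies on no $L$-trivial curve in $Z$, and let $y\in\widetilde Z$ lie over $x$. Then $L$ is positive on every curve in $\widetilde Z$ through $y$. By (2), the Seshadri constant of $L|_{\widetilde Z}$ at $y$ is positive. Hence $L$ is big on $\widetilde Z$, and so on $Z$, which is a contradiction.
\end{proof}

\section{From the equivalence relation to semiampleness}

In this section we prove that $L|_{X_0}$ is semiample. All closed subsets are given the reduced structure. We repeatedly use the following form of Frobenius descent.

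\begin{lemma}\label{lem:descent}
Let $g\colon Z_1\to Z$ be a surjective morphism of reduced projective $k$-schemes, and let $N$ be a line bundle on $Z$. Let $s$ be a section of $g^*N$ whose value at each point depends only on the image of that point in $Z$. Then $s^{p^e}$ descends to $Z$ for $e\gg0$.
\end{lemma}

\begin{proof}
The section $s$ maps $Z_1$ to the total space of $N$. The image is finite over $Z$ and bijective on points, so it maps to $Z$ by a finite universal homeomorphism. Such a morphism factors a power of Frobenius (see \cite[Lemma 1.4]{Kee99}), and the lemma follows.
\end{proof}

The hypothesis holds automatically when $g$ has connected fibres.

\subsection{Torsion on equivalence classes}

\begin{proposition}\label{prop:torsion}
In Setting \ref{setting}, $L$ is torsion on every equivalence class $Z\subseteq X_0$.
\end{proposition}

\begin{proof}
Let $\widetilde X=\mathbb P(\mcO_X\oplus\mcO_X(L))$, and let $\xi$ be the tautological class. It is nef, and $K_{\widetilde X/X}=L-2\xi$. Pulling back $Y$, $B$, and $E$, we see that $\widetilde X$ is again as in Setting \ref{setting}, with
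\[
\widetilde L=2(\xi+L)\qquad\text{and}\qquad\widetilde A=A+4\xi.
\]
So Theorem \ref{thm:numerical} applies to $\widetilde L$.

Let $\widetilde X_Z$ be the preimage of $Z$, and let $U\subseteq\widetilde X_Z$ be the complement of the two distinguished sections. This is the $\mathbb G_m$-torsor associated with $L|_Z$. Every $\widetilde L$-trivial curve is $L$-trivial, so any $\widetilde L$-class which meets $\widetilde X_Z$ is contained in it. The group $k^\times$ permutes these classes. Each class is closed and $\widetilde L$-trivial, so it meets every fibre of $\widetilde X_Z\to Z$ in a finite set.

A class which meets a distinguished section is stable under $k^\times$, and hence is disjoint from $U$. Thus every class which meets $U$ is contained in $U$. If the images in $Z$ of two such classes meet, then the classes are translates of each other, so their images coincide.

Let $\Gamma\subseteq Z$ be a curve. Since $L\cdot\Gamma=0$, the divisor $\widetilde L$ has self-intersection zero on the ruled surface over $\Gamma$. By Theorem \ref{thm:numerical}(3), this surface contains an $\widetilde L$-trivial curve which meets $U$. That curve maps onto $\Gamma$. So every curve in $Z$ lies in the image of a class contained in $U$. As $Z$ is connected, some class $\widetilde Z\subseteq U$ maps onto $Z$.

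The stabiliser of $\widetilde Z$ in $k^\times$ has finite order $n$, and it acts transitively on the fibres of $\widetilde Z\to Z$. The $n$-th power of the tautological trivialisation of $L$ on $\widetilde Z$ therefore satisfies the hypothesis of Lemma \ref{lem:descent}. So a power of it descends to a trivialisation on $Z$.
\end{proof}

\subsection{Gluing}
We need the following result of Cascini and Tanaka \cite[Theorem 1.2]{CT20}. For a projective morphism of schemes of finite type over an uncountable field of positive characteristic, a line bundle which is semiample on all closed fibres is relatively semiample.

\begin{theorem}\label{thm:fibre}
In Setting \ref{setting}, $L|_{X_0}$ is semiample.
\end{theorem}

\begin{proof}
Call a closed set \emph{saturated} if it is a union of equivalence classes. We show by Noetherian induction that $L$ is semiample on every non-empty saturated closed set $Z\subseteq X_0$.

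\medskip\noindent\textbf{Step 1.} We parametrise the general classes in $Z$.

The equivalence relation is closed. So, after a purely inseparable base change, the reduced classes of the points in a dense open subset of each component of $Z$ form a flat family. Take the closure of the corresponding locus in the Hilbert scheme of $Z$. Let $\mcU$ be the reduced universal family over this closure, and let $Q$ be its Stein factorisation. We get surjective morphisms
\[
Z\xleftarrow{\ g\ }\mcU\xrightarrow{\ f\ }Q,\qquad f_*\mcO_{\mcU}=\mcO_Q.
\]
There is a dense open subset $Q^\circ\subseteq Q$ whose points correspond to pairwise distinct classes, and $g$ maps the fibre over such a point bijectively onto its class. By flatness of the universal family and closedness of the relation, $g$ maps every fibre of $f$ into a single class.

By Proposition \ref{prop:torsion}, $g^*L$ is torsion on the reduced fibres of $f$. By the theorem of Cascini and Tanaka, after replacing $L$ by a multiple we have $g^*L\simeq f^*L_Q$ for a nef line bundle $L_Q$ on $Q$.

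\medskip\noindent\textbf{Step 2.} We find a smaller saturated set.

The equivalence relation induces a closed equivalence relation on $Q$. Each point of $Q$ is equivalent to at most one point of $Q^\circ$. Hence the saturation of a closed subset of dimension less than $\dim Q$ is again closed of dimension less than $\dim Q$. Let $Q_0$ be the saturation of $Q\setminus Q^\circ$. For $q\notin Q_0$, the preimage under $g$ of the corresponding class is exactly $f^{-1}(q)$.

Let $Q_1$ be a component of $Q$ which is not contained in $Q_0$. Choose an integral closed subscheme $\mcU_1\subseteq\mcU$ which is dominant and generically finite over $Q_1$. The class of a general point of $g(\mcU_1)$ meets $g(\mcU_1)$ in a finite set. By Theorem \ref{thm:numerical}(3), $L$ is big on $g(\mcU_1)$. So $L_Q$ is big on $Q_1$.

It follows that the saturation $Q'$ of $Q_0\cup\mathbb E(L_Q)$ has dimension less than $\dim Q$. The set $Z'=g(f^{-1}(Q'))$ is saturated and is not equal to $Z$. Moreover, $g^{-1}(Z')=f^{-1}(Q')$, and $g$ is injective over $Z\setminus Z'$. By induction, $L|_{Z'}$ is semiample.

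\medskip\noindent\textbf{Step 3.} We construct sections on $Z$.

By Lemma \ref{lem:descent}, $L_Q|_{Q'}$ is semiample. Since $Q'\supseteq\mathbb E(L_Q)$, Keel's theorem (Theorem \ref{thm:keel} in characteristic $p$) shows that $L_Q$ is semiample. Let $h\colon Q\to Q^{\dagger}$ be the associated contraction. After passing to a further multiple, $L_Q$ is the pullback of an ample line bundle on $Q^{\dagger}$. The positive dimensional fibres of $h$ lie in $Q'$, so $h^{-1}(h(Q'))=Q'$.

Let $s$ be a section of a positive multiple of $L$ on $Z'$. The morphism $g^{-1}(Z')\to h(Q')$ has connected fibres, so a power of $g^*s$ descends to $h(Q')$. A further power extends to $Q^{\dagger}$ by Serre vanishing. The pullback of this extension to $\mcU$ satisfies the hypothesis of Lemma \ref{lem:descent} with respect to $g$. Thus a power of $s$ extends to $Z$, and $L|_Z$ has no stable base point in $Z'$.

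Finally, let $x\in Z\setminus Z'$. Choose a section on $Q^{\dagger}$ which vanishes on $h(Q')$ but not at $hf(g^{-1}(x))$. A power of its pullback to $\mcU$ descends to $Z$ in the same way, and it does not vanish at $x$.
\end{proof}

\section{Proofs of the main theorems}\label{s:proofs}

We use Witaszek's criterion \cite[Theorem 1.2]{Wit24}. A line bundle on a scheme $X$ proper over an excellent scheme $S$ is relatively semiample if it is relatively semiample on $X_{\mbQ}$ and semiample on every fibre $X_s$ of positive characteristic.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $S$ is affine. The restriction $L|_{X_{\mbQ}}$ is semiample by the base point free theorem in characteristic zero \cite[Theorem 3-1-1 and Remark 3-1-2]{KMM87}. So it is enough to show that $L|_{X_s}$ is semiample for every point $s\in S$, not necessarily closed, of characteristic $p>0$.

Let $\pi\colon Y\to X$ be a log resolution. Since $(X,\Delta)$ is klt, we can write
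\[
K_Y+B'-E=\pi^*(K_X+\Delta).
\]
Here $E$ is an effective exceptional integral divisor, and $B'$ has simple normal crossing support and coefficients in $[0,1)$. By Kodaira's lemma, there is an effective $\mbQ$-Cartier $\mbQ$-divisor $N$ such that
\[
A=L-(K_X+\Delta+\epsilon N)
\]
is ample for all small rational $\epsilon>0$.

Let $\mathfrak p\subseteq\mfo$ be the prime below $s$. Choose an uncountable algebraically closed field $k\supseteq k(s)$. Choose a complete discrete valuation ring $\mfo'\supseteq\mfo_{\mathfrak p}$ with maximal ideal $\mathfrak p\mfo'$ and residue field $k$. This extension is regular, because $\mfo/\mathfrak p$ is perfect and $\mfo$ has characteristic zero.

The inclusion $k(s)\subseteq k$ defines a closed point of $S\times_{\mfo}\mfo'$. Let $R$ be the completed local ring at this point. Then $\mcO_{S,s}\to R$ is regular, and the closed fibre of $X_R$ is $X_s\otimes_{k(s)}k$. Regular base change preserves normality, regularity, simple normal crossings, and canonical divisors. It also preserves the equality $\pi_*\mcO_Y(E)=\mcO_X$.

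Pass to a connected component of $X_R$, and replace $R$ by the ring of global functions on it. Choose $\nu$ for $B'$. Then choose $\epsilon$ so small that $B''=\epsilon\pi^*N$ has multiplicity at most $1/(3\nu)$ everywhere. We are now in Setting \ref{setting}.

By Theorem \ref{thm:fibre}, $L$ is semiample on the reduction of $X_s\otimes k$. In positive characteristic, semiampleness does not depend on nilpotents, and it descends along field extensions. Hence $L|_{X_s}$ is semiample.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:regular}]
The identity is a log resolution of $(X,0)$. For (1), apply Theorem \ref{thm:main} to $L=2K_X$. The section ring of a semiample line bundle is finitely generated. For (2), note that $L-K_X$ is nef and big for every nef $L$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:contraction}]
Let $D$ be a nef Cartier divisor cutting out $\Phi$. By Kleiman's criterion, $nD-(K_X+\Delta)$ is ample for $n\gg0$. So $D$ is semiample by Theorem \ref{thm:main}, and the associated contraction has the required property.
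\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:threefolds}]
We may assume that $S$ is affine. Then $(X,\Delta)$ has a log resolution by \cite{CP19}; see \cite[Section 2]{BMP23} for the projective form of this result.
\end{proof}

\end{document}
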